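\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{asmptn}{Assumption}
\newtheorem*{LZ}{Lalley--Zheng Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Spatial epidemics below dimension six]{Spatial Epidemics at the Critical Threshold in All Dimensions Below Six}
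\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near-critical \emph{SIR} epidemics are studied in populations made up of villages of size $N$ at the points of $\Z^d$. It is shown that for every $d\le5$, if the transmission rate lies in a suitable window, an epidemic started by order $N^{2/(6-d)}$ infectives converges after rescaling to a continuous measure-valued process that lacks the branching property. Smaller epidemics converge to super-Brownian motion. This threshold was known for $d\le3$, where the limit is super-Brownian motion killed by its local time density. In dimensions four and five that density does not exist, and the transmission rate must be renormalized. For $d\le3$ the argument removes all regularity hypotheses on the initial configuration.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Spatial \emph{SIR} epidemics}
A critical spatial epidemic in dimension $d\le3$ has a threshold. In villages of size $N$, an outbreak started by far fewer than
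\[
 k_*=N^{2/(6-d)}
\]
infectives looks like a branching random walk, whereas one started by about $k_*$ infectives feels the depletion of susceptibles. This was proved by \citet{L09} for $d=1$ and by \citet{LZ} for $d=2,3$. The exponent makes sense for all $d<6$, but both the proofs and the description of the limit rest on the local time density of super-Brownian motion, which exists only for $d\le3$. We show that the threshold and its scaling limit exist in the whole range $d\le5$.

The individuals are the elements of $V=\Z^d\times\{1,\dots,N\}$. The first coordinate $\bar u$ of $u\in V$ is its \emph{site}, and the second is its \emph{label}. An infective $u$ transmits the disease to each susceptible $w$ independently with probability $p(u,w)$, and is permanently immune one time step later. Let $P$ be the uniform law on $\{x\in\Z^d:|x|\le1\}$, whose coordinates have variance $\sigma^2=2/(2d+1)$.

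\begin{asmptn}
$1\le d\le5$, and $p(u,w)=1-e^{-\lambda J(u,w)}$, where $J(u,w)=P(\bar u-\bar w)/N$.
\end{asmptn}

The model of \citet{LZ} has $p=J$, so that $\lambda=1+O(1/N)$.

\subsection{Random graph of a spatial epidemic}
Let edges between distinct $u,w\in V$ appear at the times of independent Poisson processes of rate $J(u,w)$, and let $\cG_\lambda$ be the graph present at time $\lambda$. If $I_0$ is the initially infected set, the set $I_n$ infected at time $n$ can be realized as $\{w:\dist(I_0,w)=n\}$. Let $X^N_n(x)$ be the number of its elements at site $x$, and put $\mu^N=X^N_0$.

Write $\cC(v)$ for the cluster of $v$, and $\chi(\lambda)=\E|\cC(v)|$ for the mean size of an outbreak with one initial case. On the interval where it is finite, $\chi$ increases smoothly from $1$ to $\infty$. We use this fact, Russo's formula, the BK inequality and the tree-graph inequality freely; see \citet{AN} and \citet{Gr}.

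\subsection{Earlier scaling limits}
The Feller--Watanabe operator is given by $\ip{\cF_k\mu,\varphi}=k^{-1}\sum_x\mu(x)\varphi(x/\sqrt k)$. \emph{Super-Brownian motion} will always have variance parameter $\sigma^2$ and branching rate $1$. Thus for smooth $f\ge0$ vanishing for $t\ge T$,
\begin{equation}\label{eq:sbm}
 \E_\mu e^{-\int\ip{X_t,f_t}dt}=e^{-\ip{\mu,v_0}},\qquad
 -\partial_tv=\tfrac{\sigma^2}2\Delta v-\tfrac12v^2+f,\quad v_T=0 .
\end{equation}

\begin{LZ}
Let $d=2$ or $3$, $p=J$, and $k=N^\alpha\le k_*$. Suppose that $\cF_k\mu^N\Rightarrow\mu$, where $\mu$ has compact support, and that the rescaled truncated Green potentials of $\mu^N$ converge uniformly to a jointly continuous limit. Then $\cF_kX^N_{[kt]}$ converges to super-Brownian motion if $k\ll k_*$, and to super-Brownian motion killed at the rate of its local time density if $k=k_*$.
\end{LZ}

\citet{LPZ} added a drift to this limit and proved a phase transition, under the same kind of hypothesis on $\mu$. For $d\ge4$, \citet{H23a} proved that a long-range \emph{SIR} model converges to super-Brownian motion with constant drift. His time scales correspond to $N/\log N$ for $d=4$ and $N$ for $d\ge5$, as anticipated in a remark of \citet{LZ}. For $d=4,5$ these scales are much shorter than $k_*$, and on them only close relatives interact. For super-Brownian limits of critical percolation in high dimensions, see \citet{BH}.

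\subsection{The critical window}
Following the approach of \citet{BCHSS} for finite graphs, we locate the window by means of $\chi$.

\begin{dfn}
With $\delta_0=\delta_0(d)$ the small constant of Lemma~\ref{lem:two}, let $\lambda_N$ solve $\chi(\lambda_N)=\delta_0k_*$.
\end{dfn}

\begin{thm}\label{thm:window}
As $N\to\infty$:
\begin{itemize}
\item[(i)] if $d\le3$, then $k_*(\lambda_N-1)$ has a finite limit;
\item[(ii)] if $d=4$, then $N(\lambda_N-1)-\frac{81}{32\pi^2}\log N$ has a finite limit;
\item[(iii)] if $d=5$, then $N(\lambda_N-1)\to\frac12\sum_{n\ge1}(n+1)P^{*n}(0)$.
\end{itemize}
\end{thm}

Theorem~\ref{thm:window} is proved at the end of \S\ref{ssec:laplace}.

\begin{remark}
For $d=4,5$ the value $\lambda=1$ therefore lies far below the window $\lambda_N+O(1/k_*)$. Shifts of the same orders occur in the lower bounds of \citet{H23b} for the critical probability of range-$R$ percolation. The constant in (iii) is the analogue of the one found by \citet{HS} for $d>6$.
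\end{remark}

\subsection{Scaling limit of the spatial \emph{SIR} epidemic}
Put $e_k(x)=\log(2+\sqrt k/(1+|x|))$ if $d=4$, and $e_k(x)=1/(1+|x|)$ if $d=5$.

\begin{thm}\label{thm:main}
Suppose that $k_*(\lambda-\lambda_N)\to\theta\in\R$, that $k=k(N)\to\infty$, and that $\cF_k\mu^N\Rightarrow\mu$ for a finite measure $\mu$. If $d=4$ or $5$, suppose also that
\begin{equation}\label{eq:H}
 \lim_{\rho\to0}\limsup_{N\to\infty}\max_x\frac1N\sum_{|y-x|\le\rho\sqrt k}\mu^N(y)e_k(x-y)=0 .
\end{equation}
In each of the following cases, $(\cF_kX^N_{[kt]})_{t\ge0}$ converges weakly in $D([0,\infty);M_F(\R^d))$ to a continuous process $X$ with $X_0=\mu$.
\begin{itemize}
\item[(i)] If $k/k_*\to0$, then $X$ is super-Brownian motion.
\item[(ii)] If $k=k_*$, then the law $\PP^\theta_\mu$ of $X$ depends only on $d,\theta,\mu$. With $L_t=\int_0^tX_s\,ds$,
\begin{equation}\label{eq:dual}
 \E^\theta_\mu e^{-\ip{L_t,\nu}}=\E^\theta_\nu e^{-\ip{L_t,\mu}}
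\end{equation}
for all continuous, compactly supported densities $\mu,\nu$. For no $\theta$ does the family $(\PP^\theta_\mu)_\mu$ have the branching property.
\end{itemize}
\end{thm}

Theorem~\ref{thm:main} is proved in \S\ref{sec:main}.

\begin{remark}
For $d\le3$ the theorem covers $p=J$, by Theorem~\ref{thm:window}. The limit is then that of Lalley and Zheng whenever their hypotheses hold, but $\mu$ may now have atoms and unbounded support.
\end{remark}

\begin{remark}\label{rem:H}
Condition \eqref{eq:H} holds if, for some $\gamma>d-4$, balls of radius $R\ge1$ contain $O(1+k(R/\sqrt k)^\gamma)$ initial infectives. It cannot simply be dropped. If $k_*$ infectives fill one village ($d=4$) or a ball of villages ($d=5$), a positive fraction of the mass is lost in the first generation.
\end{remark}

\begin{remark}
Two questions are left open. We do not characterize the limit for $d=4,5$ by a martingale problem. Also, for $d=5$ the window has width $N^{-2}$, and we compute its center explicitly only up to $o(1/N)$.
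\end{remark}

\subsection{Notational conventions}
We write $a\ls b$ for $a\le Cb$. Constants $C,c$ may depend on fixed data, such as $d$, $\theta$, a time horizon, a test function, a bound on the initial mass, or the number of arguments of a kernel. They never depend on $N$ or on the scale parameters $r,\delta$. At scale $r$, a point $x\in\R^d$ stands for the site nearest to $x\sqrt r$. For a function $\Phi$ of finite sets or multisets, $\Delta_z\Phi(D)=\Phi(D\cup\{z\})-\Phi(D)$ and $\Delta_Z=\prod_{z\in Z}\Delta_z$.

\section{Clusters below the critical window}

\subsection{Estimates on connection probabilities}
Let $\tau_\lambda(v,w)=\PP(w\in\cC(v))$, and let $S_\lambda(x)=\sum_{\bar w=\bar v+x}\tau_\lambda(v,w)$. Define
\[
 G_r=\sum_{n\ge0}(1-1/r)^nP^{*n},\qquad g(r)=\frac{r^{3-d/2}}N,\qquad \epsilon(\lambda)=1-\frac{\chi'(\lambda)}{\chi(\lambda)^2}.
\]
Note that $g(r)\le(r/k_*)^{1/2}$ for $r\le k_*$. With $\beta=\max(d-2,1/3)\le3d/5$ and a small $c_0>0$, put
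\[
 H^0_r(x)=r^{1-d/2}y^{-\beta}(1+y)^{-d-3},\quad y=\frac{1+|x|}{\sqrt r},\qquad H_r(x)=H_r^0(x)e^{-c_0|x|/\sqrt r}.
\]
Then $H_r(0)\gtrsim1$, $H_r\ls H_R$ for $r\le R$, and
\begin{equation}\label{eq:3G}
 H_r(x)H_r(y)\ls H_r(x+y)\big(H^0_r(x)+H^0_r(y)\big).
\end{equation}
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:two}
There is $\delta_0\in(0,1)$ such that, whenever $r=\chi(\lambda)\le\delta_0k_*$,
\[
 G_r\ls H_r,\qquad |S_\lambda-G_r|\ls g(r)H_r,\qquad 0\le\epsilon(\lambda)\le\min(Cg(r),1/2).
\]
\end{lemma}

\begin{lemma}\label{lem:three}
In the same range, with $g=g(r)$:
\begin{itemize}
\item[(a)] $\E|\cC(v)|^2=(1+O(g))r^3$;
\item[(b)] $\sum_{z,b}\PP(b\in\cC(v)\text{ and all paths from $v$ to $b$ contain }z)=(1+O(g))r^2$;
\item[(c)] $\epsilon(\lambda)=N^{-1}(P*G_r^{*3})(0)+O(g^{8/7})$.
\end{itemize}
\end{lemma}

By symmetry in the labels, Lemma~\ref{lem:two} gives $\tau_\lambda(u,w)\ls1_{\{u=w\}}+H_r(\bar u-\bar w)/N$. Since $(1/\chi)'=\epsilon-1$, it also gives $\chi(\lambda_N-s)\le2/s$, and hence $\epsilon(\lambda_N-s)\ls(sk_*)^{-1/2}$. Integrating, we find that if $k_*(\lambda-\lambda_N)$ is bounded, then
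\begin{equation}\label{eq:chi}
 s\chi(\lambda-s)=1+O\big((sk_*)^{-1/2}\big)\qquad\text{for }C/k_*\le s\le\lambda .
\end{equation}
The case $s=\lambda$ shows that $\lambda\to1$.

\subsection{Diagrams}
Let $\psi(x)=\max(1,|x|^{-3d/10})$ on $\R^d$. The function $\psi^3$ is locally integrable, and for $L\ge1$,
\begin{equation}\label{eq:psi}
 \psi(x)\wedge\psi(y)\ls\psi(x+y),\qquad (\psi^2e^{-c|\cdot|})*\psi^2\ls\psi,\qquad \psi(x/\sqrt L)\le L^{3/4}\psi(x).
\end{equation}
For a finite family $Y$ of points let $\psi(y,Y)=\max_{z\in Y}\psi(y-z)$. Let $F(Y)$ be the maximum, over spanning trees of $Y$, of the product of $\psi$ over the edges. Both equal $1$ if $Y$ is empty. We write $F(Y,Y')$ for $F(Y\cup Y')$. Then
\begin{equation}\label{eq:F}
 F(Y)\psi(y,Y)\le F(Y,y)\ls F(Y)\psi(y,Y).
\end{equation}
For the upper bound, take an optimal tree, reattach the other neighbors of $y$ to its nearest neighbor, and use \eqref{eq:psi}. By H\"older's inequality,
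\begin{equation}\label{eq:rule}
 \int F(Y,y)F(Y',y)^2e^{-c|y-y_0|}\,dy\ls F(Y)F(Y')^2
\end{equation}
uniformly in $Y,Y',y_0$. An application of \eqref{eq:rule} will be called \emph{integrating out} $y$.

An \emph{arrow} at a site $x$ points to an independent random vertex $w$ with law $P(x-\bar w)/N$. A path from the arrow is a path from $w$. A \emph{diagram} is a graph built from the empty graph by moves that each add one \emph{external} node $z$:
\begin{itemize}
\item[(a)] $z$ is isolated;
\item[(b)] $z$ is joined by a new line to an existing node, or $z$ subdivides an existing line;
\item[(c)] $z$ is joined to a new \emph{internal} node $y$ that subdivides an existing line;
\item[(d)] $z$ is joined to two new internal nodes $y,y'$ that subdivide existing lines.
\end{itemize}
External nodes are placed at given vertices; those of degree one may instead be arrows. A \emph{realization} places the internal nodes at vertices and represents the lines by edge-disjoint paths. Paths may have length zero, but every cycle must have positive length. We sometimes allow only paths with a bounded number of edges of a given kind.

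\begin{lemma}\label{lem:diagram}
Let $1\le r\le k_*$ and $\kappa=r^{1-d/2}/N$. Suppose that an allowed path joins $u$ to $w$ with probability $\ls1_{\{u=w\}}+H_{Cr}(\bar u-\bar w)/N$. Place the external nodes at points $Y$ at scale $r$, with independent uniform labels. Then a realization exists with probability
\[
 \ls\kappa^{n_b+n_d}(\kappa r)^{n_c}\,\frac{F(Y)^2}{F(Y')}\prod_{\rm components}e^{-c\diam}.
\]
Here $n_b,n_c,n_d$ count the moves, $Y'$ consists of the nodes added by (a) or (c), and the diameters are those of the external nodes in each component.
\end{lemma}

\begin{proof}
Apply BK and sum over the internal nodes. The lines of length zero form a forest, so averaging over all labels gives each of them a factor $1/N\ls H_r(0)/N$. Thus every line costs $\ls\kappa\psi^2e^{-c|\cdot|}$, and every internal node costs $r/\kappa$ times an integral over $\R^d$. As $\kappa r^2=g(r)\le1$, this gives the stated powers. The exponentials give the last product and localize the internal nodes.

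By \eqref{eq:psi}, subdividing a line at $y$ multiplies the product of the factors $\psi^2$ by $\ls\psi(y,\text{earlier nodes})^2$. Compare this with \eqref{eq:F}, one move at a time, and write $\Phi=\psi(z,\text{earlier nodes of }Y')$. The product is $\ls F(\text{all nodes})^2$ times one factor for each move. For (a)--(d) these factors are
\[
 \frac1\Phi,\qquad1,\qquad\Big(1\wedge\frac{\psi(z-y)}\Phi\Big)^2\le\frac{\psi(z-y)}\Phi,\qquad
 \big(\psi(z-y)\wedge\psi(z-y')\big)^2\le\psi(z-y)\psi(z-y').
\]
The product of the $\Phi$'s is comparable to $F(Y')$. Each internal node carries just one extra factor $\psi$, so it can be integrated out.
\end{proof}

\begin{remark}\label{rem:labels}
By symmetry the bound also holds if some of the nodes are fixed distinct vertices and only the other labels are averaged. Hence, when two such probabilities share only distinct vertices, the label average of their product is bounded by the product of the bounds. At scale $r\to\infty$, the set on which two points share a site has vanishing measure. Whenever the bound is integrable, dominated convergence therefore lets us ignore all coincidences of vertices.
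\end{remark}

\subsection{Cluster kernels}\label{ssec:kernels}
For the rest of this section $k=k_*$, and space is viewed at scale $k$, so that a sum over $V$ is $k^3$ times an integral. Fix an \emph{offset} $\zeta\in\R$. For small $\delta>0$ consider the graph with intensity
\[
 \lambda^\delta=\lambda_N+(\zeta-1/\delta)/k,\qquad\text{so that}\qquad\chi(\lambda^\delta)=\delta k(1+O(\delta^{1/2})).
\]
Let $\pi^D(x;B)$ be the probability that an arrow at $x$ is connected to every vertex of $B$ once the vertices of $D$ are deleted. For tuples $E$ and $B$ of $i\ge0$ and $j\ge1$ points, given distinct labels, put $A=(x,E)$ and define the \emph{cluster kernel of type $(i,j)$} by
\[
 K_\delta(A;B)=k^{2i+j+1}\Delta_E\pi^\emptyset(x;B).
\]
We call $x$ the root and the points of $B$ the legs.

For any $D$, $|\Delta_E\pi^D(x;B)|$ is at most $2^i$ times the probability of the following event: in the undeleted graph the arrow is connected to all of $B$, and each $e\in E$ lies on a self-avoiding path from the arrow to a point of $B$. On this event a diagram is realized. Start from $b_1$ and join it to the arrow by (b). Add the other legs by (c). Add each $e$ by (b) if it is already covered, and otherwise by (d), following its path in both directions until it meets what has been built. With $F_\delta(Y)=F(Y/\sqrt\delta)$, Lemma~\ref{lem:diagram} at $r=\delta k$ gives
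\begin{equation}\label{eq:reg}
 k^{2i+j+1}\sup_D|\Delta_E\pi^D(x;B)|\ls\delta^{(1-\frac d2)(i+1)+(2-\frac d2)(j-1)}\,\frac{F_\delta(A,B)^2}{F_\delta(B)}\,e^{-c\diam(A,B)/\sqrt\delta}.
\end{equation}

Call a function of $(A;B)$ \emph{regular} if its modulus obeys this bound. With $\omega(x)=(1+|x|)^{-d-1}$, define
\[
 \|K\|_\delta=\delta^{-(i+2j-1)}\int|K(A;B)|\,F_\delta(A)F_\delta(B)^2\omega(x)\,dA\,dB .
\]
Given partitions $E=E_1\sqcup E_2$ and $B=B_1\sqcup B_2$ with $B_2\ne\emptyset$, define
\[
 (K_1\circ_lK_2)(x,E;B)=\int K_1(x,E_1;B_1,y,Z)\,K_2(y,Z,E_2;B_2)\,dy\,dZ,\qquad|Z|=l.
\]
Finally, let $\Gamma_\delta$ be the kernel of $(1/\delta-\sigma^2\Delta/2)^{-1}$, so that $\delta^2\partial_\delta\Gamma_\delta=\Gamma_\delta*\Gamma_\delta$. For $\delta_1\le\delta$, let $U_{\delta_1,\delta}$ act on the root and on every leg by $\mathrm{Id}+(1/\delta_1-1/\delta)\Gamma_\delta*$.

\begin{lemma}\label{lem:norm}
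\textup{(a)} Regular kernels have norm $O(1)$. If one of $K_1,K_2$ is regular and $K$ is the other, then $\|K_1\circ_lK_2\|_\delta\ls\delta^{1+l/2}\|K\|_\delta$.

\textup{(b)} If $i+j\ge2$, then $\|U_{\delta_1,\delta}K\|_\delta\ls(\delta_1/\delta)^{(i+j-2)/4}\|K\|_{\delta_1}$.
\end{lemma}

\begin{proof}
(a) Rescale space by $\sqrt\delta$. For the composition this produces the factor $\delta^{1+(3-d/2)l}\le\delta^{1+l/2}$. The exponential in \eqref{eq:reg} localizes each integration and lets us move $\omega$ from one argument to another. The first assertion follows by integrating out $A$ and then all legs but one.

Put $A_1=(x,E_1)$ and $Y=(y,Z)$. If $K_1$ is regular, we must integrate
\[
 F(A_1,B_1,Y)^2F(B_1,Y)^{-1}F(A_1,E_2)F(B_1,B_2)^2 .
\]
Integrating out $A_1$ and then $B_1$ leaves $F(Y)F(E_2)F(B_2)^2$, which is at most the weight in $\|K_2\|_\delta$. If $K_2$ is regular, integrating out $E_2$ leaves
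\[
 F(A_1)\,\frac{F(Y,B_2)^2F(B_1,B_2)^2}{F(B_2)}\ls F(A_1)F(Y,B_1,B_2)^2F(B_2),
\]
because $F(B_1,B_2)/F(B_2)\ls F(Y,B_1,B_2)/F(Y,B_2)$ by \eqref{eq:F}. Integrating out $B_2$ leaves the weight in $\|K_1\|_\delta$.

(b) Let $L=\delta/\delta_1$. Expand $U$ and move the convolutions onto the weight. Each has kernel $\ls L\delta^{-d/2}(\psi^2e^{-c|\cdot|})(\cdot/\sqrt\delta)$, and $F_\delta(Y)\le L^{\frac34(|Y|-1)_+}F_{\delta_1}(Y)$.

Convolving the root turns $\omega F_\delta(A)$ into at most $CL\omega F_\delta(E)$. So, whether or not the root is convolved, $A$ costs at most $L^{1+\frac34(i-1)_+}$.

Suppose that $n$ legs are convolved, and let $B_0$ be the others. By \eqref{eq:psi} and \eqref{eq:F}, used one leg at a time, $F_\delta(B)^2$ turns into at most $CL^nF_\delta(B)F_\delta(B_0)$. For $n<j$ this costs at most $L^{\frac74(j-1)}$. For $n=j$ the last convolution meets only one factor $\psi$ and removes it, so the cost is $L^{j+\frac34(j-2)_+}$. Thus $B$ costs at most $L$ if $j=1$, and $L^{2+\frac74(j-2)}$ if $j\ge2$. Multiply the two costs and divide by $L^{i+2j-1}$.
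\end{proof}

We shall expand set functions as follows. Order $V$. For $W'\subset W$ and finite $\cC$, telescoping gives
\begin{equation}\label{eq:tele}
 \Phi(\cC\cap W)=\Phi(\cC\cap W')+\sum_{z\in\cC\cap W\setminus W'}\Delta_z\Phi(\cC\cap W_z),\qquad W_z=W'\cup\{y\in W:y<z\}.
\end{equation}
Iterating with $W'=\emptyset$ gives Newton's formula, in which the sets $W_Z$ do not depend on $\cC$:
\begin{equation}\label{eq:newton}
 \Phi(\cC)=\sum_{Z\subset\cC,\,|Z|<n}\Delta_Z\Phi(\emptyset)+\sum_{Z\subset\cC,\,|Z|=n}\Delta_Z\Phi(\cC\cap W_Z).
\end{equation}

\begin{lemma}\label{lem:flow}
For each type and each $n\ge1$,
\[
 \delta^2\partial_\delta K_\delta=\sum_{l<n}\frac1{l!}\sum_{\rm partitions}K_\delta\circ_lK_\delta+R_\delta,\qquad\limsup_{N\to\infty}\|R_\delta\|_\delta\ls\delta^{1+n/2},
\]
and $\|R_\delta\|_\delta$ is bounded in $N$, locally uniformly in $\delta$.
\end{lemma}

\begin{proof}
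Let $\cC^D$ be the cluster of the arrow after $D$ is deleted. By Russo's formula and conditioning on $\cC^D$,
\[
 \partial_\lambda\pi^D(x;B)=\sum_{B_1\sqcup B_2=B,\,B_2\ne\emptyset}\ \sum_{y\in V}\E\big[1\{B_1\cup\{y\}\subset\cC^D\}\,\pi^{D\cup\cC^D}(\bar y;B_2)\big].
\]
Apply $\Delta_E$ at $D=\emptyset$. The result is a sum over $E_1\cup E_2=E$, where $\Delta_{E_1}$ acts on $\cC^D$ and $\Delta_{E_2}$ on the other occurrence of $D$. Expand $\Phi(\cC)=\Delta_{E_2}\pi^{\cC}(\bar y;B_2)$ by \eqref{eq:newton}. The term of order $l<n$ is
\[
 \sum_y\sum_{|Z|=l}\Delta_{E_1}\pi^\emptyset(x;B_1,y,Z)\,\Delta_Z\Delta_{E_2}\pi^\emptyset(\bar y;B_2).
\]
Multiply by $k^{2i+j}$, since $\delta^2\partial_\delta=k^{-1}\partial_\lambda$. If $E_1\cap E_2=\emptyset$ we obtain $K_\delta\circ_lK_\delta/l!$, with an error $o(1)$ in norm by Remark~\ref{rem:labels} and Lemma~\ref{lem:norm}(a). A term with $e\in E_1\cap E_2$ obeys the same bound as the term with $e$ removed from $E_2$. It also tends to zero almost everywhere, since \eqref{eq:reg} gives it an extra factor $k^{-2}$. So it is $o(1)$ in norm.

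A remainder term has the form $1\{B_1\cup\{y\}\cup Z\subset\cC^D\}\Delta_Z\Phi(\cC^D\cap W)$. Fix the graph, and suppose that some $e\in E_1$ is on no self-avoiding path from the arrow to $B_1\cup\{y\}\cup Z$. Apply \eqref{eq:tele}, with $W'$ the set of vertices of $W$ that no self-avoiding path from the arrow reaches through $e$. The first term is unaffected by deleting $e$, so $\Delta_{E_1}$ annihilates it. The other terms have the original form, with $Z$ enlarged by a vertex that is reached through $e$. After at most $i$ such steps every $e\in E_1$ is on a path to $B_1\cup\{y\}\cup Z$, which is the event estimated in \eqref{eq:reg}. The remainder is therefore bounded by finitely many compositions $\circ_l$ of regular kernels, with $n\le l\le n+i$. Lemma~\ref{lem:norm}(a) finishes the proof.
\end{proof}

\subsection{Agreement to all orders}
Consider two sequences of village sizes $N,N'\to\infty$. Primes refer to the second sequence.

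\begin{prop}\label{prop:agree}
After passing to subsequences, there is $\zeta\in\R$ with the following property. If the first sequence has offset $0$ and the second has offset $\zeta$, then for every type $(i,j)$ and every $\gamma$,
\[
 D_{ij}(\delta):=\limsup\|K_\delta-K'_\delta\|_\delta=O(\delta^\gamma)\qquad\text{as }\delta\to0.
\]
\end{prop}

\begin{proof}
The offset is arbitrary until the last paragraph.

\step{A. Compactness for type $(0,1)$.}
Let $\lambda=\lambda_N-a/k$ and $\lambda_1=\lambda_N-a_1/k$, with $a_1>a\ge0$. Splitting a path at its first edge outside $\cG_{\lambda_1}$ gives
\begin{equation}\label{eq:SL}
 S_\lambda\le S_{\lambda_1}+(\lambda-\lambda_1)S_{\lambda_1}*P*S_\lambda .
\end{equation}
By \eqref{eq:chi}, the ratio of the total masses of the two sides tends to $1$ as $a_1\to\infty$. By Lemma~\ref{lem:two}, $S_\lambda/k$ is therefore close in $\ell^1$ to its convolution with $G_r/r$, where $r=\chi(\lambda_1)$. Hence the functions $k^{d/2-1}(P*S_\lambda)(\sqrt k\,\cdot)$ are relatively compact in $L^1(\R^d)$. They are Lipschitz in $a$, because $0\le\partial_\lambda S\le S*P*S$.

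Pass to subsequences along which they converge for all $a$. Then $K_\delta(x;b)\to t_\delta(b-x)$ in norm, where $t_\delta$ is even, and likewise for $K'$. By Lemma~\ref{lem:two} and the local central limit theorem,
\begin{equation}\label{eq:t}
 \delta^{-1/2}(t_\delta-\Gamma_\delta)\quad\text{and}\quad\delta\,\partial_\delta t_\delta\quad\text{are regular.}
\end{equation}

\step{B. Types with $i+j=2$.}
By BK, $-\Delta_e\pi^\emptyset(x;b)$ lies between $0$ and $(J\tau)(x,e)\tau(e,b)$. Similarly, $\pi^\emptyset(x;b_1,b_2)\le\sum_y(J\tau)(x,y)\tau(y,b_1)\tau(y,b_2)$. By Lemma~\ref{lem:three}(a,b), these inequalities lose a fraction $O(\delta^{1/2})$ of the total mass. By Lemma~\ref{lem:two}, both kernels are thus within relative $L^1$ distance $O(\delta^{1/2})+o(1)$ of the corresponding expressions in $\Gamma_\delta$, which do not depend on the sequence. The bound \eqref{eq:reg} is scale invariant and integrable against the weight. It follows that $D_{11}(\delta)\to0$ and $D_{02}(\delta)\to0$.

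All $D_{ij}$ are bounded. We now assume that they are all $O(\delta^\gamma)$, and aim to replace $\gamma$ by $\gamma+2/5$. Take $n>2\gamma+1$ in Lemma~\ref{lem:flow} and subtract the equations for $K$ and $K'$. By Lemma~\ref{lem:norm}(a), the remainders and the terms with $l\ge1$ contribute $O(\delta^{\gamma+3/2})$ in limiting norm.

\step{C. Reduction to type $(0,1)$.}
Suppose that $D_{01}=O(\delta^{\gamma+2/5})$, and induct on $i+j\ge2$. The terms with $l=0$ are of two kinds. Either both factors have smaller $i+j$, or a kernel of type $(0,1)$ acts on the root or on one leg of a kernel of type $(i,j)$. Using \eqref{eq:t}, we get
\[
 \delta^2\partial_\delta(K-K')=\sum_{\text{root and legs}}\Gamma_\delta*(K-K')+\text{a term of limiting norm }O(\delta^{\gamma+7/5}).
\]
The linear part has propagator $U$. By Duhamel's formula and Lemma~\ref{lem:norm}(b),
\[
 D_{ij}(\delta)\ls(\delta_1/\delta)^{(i+j-2)/4}D_{ij}(\delta_1)+\int_{\delta_1}^\delta u^{\gamma+7/5}\frac{du}{u^2}.
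\]
Let $\delta_1\to0$, using Step B if $i+j=2$. This gives $D_{ij}=O(\delta^{\gamma+2/5})$.

\step{D. Type $(0,1)$.}
Put $w=t_\delta-t'_\delta$ and $m=\int w$. For almost every $\delta$,
\[
 \delta^2\partial_\delta w=2\Gamma_\delta*w+h,\qquad\|h\|_1\ls\delta^{\gamma+5/2}.
\]
The function $w^\circ=w-m\delta^{-2}\Gamma_\delta^{*2}$ solves the same equation with source $h^\circ=h-(\int h)\delta^{-2}\Gamma_\delta^{*2}$. Both $w^\circ$ and $h^\circ$ are even and have integral zero. The symmetric second difference of $\Gamma_\delta^{*2}$ with step $y$ has $L^1$ norm at most $\|\Gamma_\delta(\cdot+y)-\Gamma_\delta\|_1^2\ls\delta|y|^2$. So for even $\phi$ with integral zero,
\[
 \delta^{-1}\|U_{\delta_1,\delta}\phi\|_1\ls\delta_1^{-1}\int|\phi(x)|(1+|x|^2/\delta_1)\,dx .
\]
By \eqref{eq:t}, the right side is $O(\delta_1^{1/2})$ for $\phi=w^\circ_{\delta_1}$. For $\phi=h^\circ_{\delta_1}$ it is $O(\delta_1^{\gamma+3/2}\log^2\delta_1)$, since \eqref{eq:t} provides exponential tails. Duhamel's formula, started from $\delta_1\to0$, gives
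\[
 \|w^\circ\|_1/\delta\ls\delta^{\gamma+1/2}\log^2\delta,\qquad\text{so}\qquad D_{01}(\delta)\ls\delta^{\gamma+2/5}+|m|/\delta .
\]

It remains to control $m$, which satisfies $\partial_\delta(m/\delta^2)=\delta^{-4}\int h=O(\delta^{\gamma-3/2})$. For $\gamma=0$ and $\gamma=2/5$, integration from a fixed $\delta$ gives $m/\delta=O(\delta^{\gamma+1/2})$. So we reach $\gamma=4/5$ for every offset. The derivative is then integrable at $0$, and $m/\delta^2$ has a finite limit.

Since $\int t'_\delta$ is the limit of $\chi(\lambda^\delta)/k$ along the second sequence, and $\partial_\lambda\chi=(1-\epsilon)\chi^2$, raising the offset by $\zeta$ lowers the limit of $m/\delta^2$ by $\zeta$. Choose $\zeta$ so that this limit is zero. For $\gamma\ge4/5$ we may now integrate from $0$, and again $m/\delta=O(\delta^{\gamma+1/2})$. The induction therefore continues indefinitely.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Spatial epidemics in dimensions $d\le5$}\label{sec:main}

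\subsection{Strategy}
The likelihood ratios of \citet{LZ} involve the local time density, so we compare two village sizes directly. We cut the epidemic into subcritical clusters of time scale $\delta k$ and exchange these one at a time, as in Lindeberg's proof of the central limit theorem. The exchanges lose a fixed power of $\delta$, which Proposition~\ref{prop:agree} more than repays.

Some ingredients have well-known antecedents. Induction on a flow equation, with one parameter fixed by a boundary condition, is the renormalization method of \citet{Po}. Differential equations for cluster moments yield superprocess limits in \citet{Hu}. Critical components are assembled from barely subcritical ones in \citet{BBSW}.

Let $f(t,x)\ge0$ be smooth and bounded with bounded derivatives, nonincreasing in $t$, and zero for $t\ge T$. We study
\[
 Q_N=\E\exp\Big\{-k^{-2}\sum_wf\big(\dist(I_0,w)/k,\ \bar w/\sqrt k\big)\Big\}.
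\]
The limits of these functionals determine the law of any continuous limit process.

\subsection{Modified epidemic}\label{ssec:modified}
Call an edge of $\cG_\lambda$ \emph{$s$-marked} if it is not in $\cG_{\lambda-s}$. Let $\dist_s(u,w)$ be the least number of $s$-marked edges on a path from $u$ to $w$, so that $\dist_\lambda=\dist$. For $s'<s$, the $s$-marked edges are $s'$-marked independently with probability $s'/s$. Hence
\begin{equation}\label{eq:thin}
 \PP(\dist_s(u,w)\le n)\le(1-s'/s)^{-n}\tau_{\lambda-s'}(u,w).
\end{equation}
Taking $s'=C/r$ shows that paths of length at most $Tr$, or with at most $Tsr$ marks when $sr$ is large, join $u$ to $w$ with probability $\ls1_{\{u=w\}}+H_r(\bar u-\bar w)/N$, for $r\le k_*$.

\begin{lemma}\label{lem:marks}
Let $0<\eta<1$, $C(\eta)/k_*\le s\le\lambda/2$ and $n\ge1$. Then
\begin{align}
 \sum_w\PP\big(\dist_s(v,w)\le n,\ \dist(v,w)>(1+\eta)\lambda n/s\big)&\ls s^{-1}\eta^{-2}e^{-c\eta^2n},\label{eq:m1}\\
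 \PP\big(\dist_s(v,w)>(1+\eta)n\ \big|\ \dist(v,w)\le\lambda n/s\big)&\le e^{-c\eta^2n}.\label{eq:m2}
\end{align}
Moreover, if $m\to\infty$ and $m/k_*\to0$, then a ball of radius $m$ in $\cG_\lambda$ has mean size $(1+o(1))m$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:m2} is Chernoff's bound for the marks on a geodesic.

For \eqref{eq:m1}, let $s_i=sq^{-i}$, with $q\in[1/4,1/2]$ chosen so that the sequence ends at $\lambda$. Let $\eta_i=c\eta2^{-i/8}$, $n_0=n$ and $n_{i+1}=(1+\eta_i)n_i/q$. On the event in \eqref{eq:m1} there is an $i$ with $\dist_{s_i}\le n_i$ and $\dist_{s_{i+1}}>n_{i+1}$. So some self-avoiding path from $v$ to $w$ has $M>n_{i+1}$ edges that are $s_{i+1}$-marked, of which at most $qM/(1+\eta_i)$ are $s_i$-marked.

Record only these $M$ edges and $w$. By BK and \eqref{eq:chi}, the expected number of records of length $M$ is $\ls s_{i+1}^{-1}\exp\{CM(s_ik_*)^{-1/2}\}$. Each has so few $s_i$-marks with conditional probability at most $e^{-c\eta_i^2M}$. The second exponent dominates for all $i$ once $sk_*\ge C(\eta)$. Summing over $M$ and $i$ gives \eqref{eq:m1}.

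Finally, fix an integer $n$ and let $sk_*\to\infty$. The same count gives $\E\#\{w:\dist_s(v,w)\le n\}\le(n+1+o(1))/s$. Applied in $\cG_{\lambda-\eps s}$, it gives the lower bound
\[
 \chi(\lambda-\eps s)-\chi(\lambda-s)\sum_{M>n}\big((1-\eps)s\chi(\lambda-s)\big)^M=\frac{1-(1-\eps)^{n+1}+o(1)}{\eps s}.
\]
Letting $\eps\to0$ shows that the mean is $(n+1+o(1))/s$. The last assertion follows from this and \eqref{eq:m1}--\eqref{eq:m2}, on taking $s=a/m$ with $a$ large.
\end{proof}

If $k=k_*$, take $s=\lambda-\lambda^\delta$. If $k\ll k_*$, take $s=1/(\delta k)$. The \emph{modified epidemic} infects $w$ at the \emph{level} $\dist_s(I_0,w)$. Let $Q_N^\delta$ be $Q_N$ with $\dist/k$ replaced by $\delta\dist_s$. Apply Lemma~\ref{lem:marks} at a finite grid of times and sum over $v\in I_0$. This gives
\begin{equation}\label{eq:QQ}
 \lim_{\delta\to0}\limsup_{N\to\infty}|Q_N-Q^\delta_N|=0,
\end{equation}
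uniformly over initial sets that are independent of the graph and have mean size $O(k)$.

The modified epidemic can be explored one cluster at a time. The state consists of a set $D$ of removed vertices and a family $I$ of pending arrows, each with a level. Take an arrow of least level $\ell\le T/\delta$, and reveal its unmarked cluster $\cC$ in the complement of $D$. The vertices of $\cC$ have level $\ell$. Add them to $D$, and let each emit a Poisson($s$) number of arrows of level $\ell+1$.

Let $u(I,D)$ be the Laplace functional of the vertices found from the state $(I,D)$ onward. Give the vertices independent standard exponential variables. Call $w$ \emph{hit} if its variable is less than $k^{-2}f(\delta\ell,\bar w/\sqrt k)$, where $\ell$ is its level, and \emph{green} if its variable is less than $k^{-2}\|f\|_\infty$. Then $u(I,D)$ is the probability of no hit. A \emph{witness} is a self-avoiding path with at most $T/\delta$ marks from an arrow to a green vertex. An arrow or a removed vertex can affect the outcome only if it belongs to a witness. In particular, one arrow changes $u$ by $O(1/k)$.

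\subsection{Convergence of Laplace functionals}\label{ssec:laplace}
Let $k=k_*$. For a density $\mu$, write $Q_N(\mu)$ and $Q^\delta_N(\mu)$ for the functionals when $I_0$ consists of the endpoints of a Poisson process of arrows with intensity $k\mu(x)\,dx$. They are Lipschitz functions of $\mu\in L^1$, uniformly in $N$ and $\delta$.

\begin{prop}\label{prop:lind}
Take the sequences and offsets of Proposition~\ref{prop:agree}, with $N\le N'$. Suppose that $k(\lambda-\lambda_N)\to\theta$ and $k'(\lambda'-\lambda_{N'})\to\theta+\zeta$. If $\mu$ is bounded and compactly supported, then
\[
 \limsup|Q^\delta_N(\mu)-Q^\delta_{N'}(\mu)|\ls\delta^{1/4}.
\]
The same holds for $T=\infty$ and constant $f$, provided $\lambda\le\lambda_N$ and $\lambda'\le\lambda_{N'}$.
\end{prop}

\begin{proof}
In both cases, paths with at most $T/\delta$ marks satisfy the hypothesis of Lemma~\ref{lem:diagram} with $r=k$ and $\kappa=k^{-2}$, uniformly in $\delta$. Note also that $ks$ and $k's'$ both tend to $\theta+1/\delta$.

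\step{A. Interpolation.}
Run the exploration of the primed model. Let $(I'_n,D'_n)$ be its states, and let $Z_n\le1$ be the Laplace weight accumulated in the first $n$ steps. Give each removed vertex and each emitted arrow a uniform position in the cube of $\R^d$ that represents its site.

Put $q=k/k'$. \emph{Transfer} a state to the unprimed model by keeping each arrow with probability $q$ and each removed vertex with probability $q^2$, and giving the latter fresh uniform labels. The expectation of $Z_n$ times the value of $u$ at the transferred state equals $Q_N^\delta(\mu)$ for $n=0$, and tends to $Q^\delta_{N'}(\mu)$ as $n\to\infty$. We sum its increments.

Let $x$ be the arrow about to be processed, and let $(I,D)$ be the transfer of the rest of the state. A cluster produces \emph{items} of three kinds: removals, arrows and hits. In the unprimed model their rates per vertex are $1$, $s$ and $f/k^2$. In the primed model, after transfer, they are $q^2$, $qs'$ and $f/k'^2$. Arrows and hits come in Poisson numbers. After multiplication by $k^2$ and $k'^2$ respectively, the two lists of rates agree, up to a factor $1+o(1)$ for arrows and a uniform error $o(1)$ for hits.

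For a family $\mathcal S$ of items, let $\Phi(\mathcal S)$ be zero if $\mathcal S$ contains a hit, and otherwise the value of $u$ at $(I,D)$ with $\mathcal S$ added. By the Markov property of the unprimed exploration, the increment is
\begin{equation}\label{eq:incr}
 \E\Big[Z_n\big\{\Phi(\mathcal S')-\Phi(\emptyset)\big\}-qZ_n\big\{\Phi(\mathcal S)-\Phi(\emptyset)\big\}\Big].
\end{equation}
Here $\mathcal S'$ comes from the primed cluster of $x$ off $D_n'$, and $\mathcal S$ from the unprimed cluster of $x$ off $D$.

Expand $\Phi$ by \eqref{eq:newton} with $n=9$. The factorial moments of $\mathcal S$ are $\pi^D(x;B)$ times the rates. In the terms with $|B|\le8$, expand $\pi^D$ in $D$, again with $n=9$. Do the same for $\mathcal S'$. The resulting terms are indexed by $x$, a tuple $E\subset D'_n$ of size $i$, and a tuple $B$ of $j$ items.

\step{B. The past.}
Sum over all steps the tuples $(x,E,W)$, where $W$ is a tuple of other pending arrows of $I_n'$. We claim that their expected density is
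\begin{equation}\label{eq:past}
 \ls(k'/\delta)^{1+|W|}k'^{2i}F(x,E,W)\,\omega(x).
\end{equation}
Indeed, $E$ and the vertices that emitted $x$ and $W$ have been reached without using these arrows. By the Mecke formula for Poisson processes, each emitted arrow gives a factor $s'$, and we are left with the probability that a family $Y$ of vertices all have level at most $T/\delta$. Add each of them to a diagram by (c), or by (a) followed by a line to a new initial arrow. Integrating out the initial arrows in Lemma~\ref{lem:diagram} gives $k'^{-|Y|}F(Y)$, with exponential decay away from the support of $\mu$. If $x$ or a member of $W$ is itself an initial arrow, it contributes the density $k'\mu$ instead. This proves \eqref{eq:past}. After transfer, the factor $k'/\delta$ for a member of $W$ becomes $k/\delta$.

\step{C. The future.}
Whatever the removed set, $|\Delta_B\Phi|$ is at most $2^j$ times the probability that every arrow and every removal in $B$ belongs to a witness. On this event build a diagram as follows.

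Add the hits by (a). For each arrow of $B$, follow its witness. Either it meets what has been built, which is move (c), or it first reaches a green vertex, which is (a) followed by (b). A removal that is already covered is added by (b). For any other removal, follow its witness in both directions. Each direction either meets what has been built or forms an \emph{arm}, added by (b), that ends at a new green vertex or a new arrow. The removal is added by (d), (c) or (a) according as it has zero, one or two arms.

Once its end has been summed, an arm to a green vertex costs $k^{-2}k^3k^{-2}=k^{-1}$. By Step B, an arm to an arrow of $I$ costs $1/(\delta k)$. So each item of $B$, together with its rate and its arms, costs $\ls k^{-2}/\delta$ if it was added by (a) or (c), and $\ls k^{-2}$ otherwise. The ends of the arms occur in the factor $F^2$ of Lemma~\ref{lem:diagram} and at most once in \eqref{eq:past}, so they can be integrated out.

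Let $\Psi(A;B)$, with $A=(x,E)$, be the expected density of $(x,E)$ summed over steps and weighted by $Z_n\Delta_B\Phi(\emptyset)$ and the unprimed rates. We average it over labels, sum it over the kinds of items, and normalize it by $k^{2j}/k'^{2i+1}$. We have shown that
\begin{equation}\label{eq:context}
 |\Psi|\ls\frac{\omega(x)F(A)}\delta\max_{B'\subset B}\frac{F(B)^2}{\delta^{|B'|}F(B')}
 \ls\delta^{-1-3i/4-7j/4}\omega(x)F_\delta(A)F_\delta(B)^2 .
\end{equation}
For the last step, list $B'$ first in \eqref{eq:F} and use \eqref{eq:psi}. Consequently,
\begin{equation}\label{eq:pair}
 \int|K\Psi|\ls\delta^{(i+j)/4-2}\|K\|_\delta .
\end{equation}

\step{D. Summation.}
The powers of $k$ and $k'$ now cancel; in the unprimed half of \eqref{eq:incr} this uses the factor $q^{2i+1}$ from retaining $x$ and $E$. By Remark~\ref{rem:labels}, the terms with $i,j\le8$ add up to
\[
 \sum_{i,j}\frac1{i!\,j!}\int(K'_\delta\Psi-K_\delta\Psi^+)+o(1).
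\]
Here $\Psi^+$ is defined like $\Psi$, but conditionally on all of $E$ being retained. It also satisfies \eqref{eq:context}. The difference $\Psi^+-\Psi$ involves a further difference of $\Phi$ at a point of $E$. By Step C this brings a factor $k^{-2}$ at almost every $(A;B)$. By dominated convergence we may thus replace $\Psi^+$ by $\Psi$. Proposition~\ref{prop:agree} and \eqref{eq:pair} show that the sum is $O(\delta^\gamma)$ for every $\gamma$, in the limit.

The remainders with $i=9$ are $O(\delta^{1/4})$ by \eqref{eq:reg} and \eqref{eq:pair}. In those with $j=9$, $\Delta_B\Phi$ is evaluated in the presence of other items of the same cluster. So up to nine arms may end at arrows among these items. Append those arrows to $B$. Each is added by (b), and with its rate it costs $k^{-2}s\ls k^{-2}/(\delta k)$. This is the cost of an ordinary item times the cost already charged for the arm. Hence \eqref{eq:context} holds with $i=0$ and $9\le j\le18$. Since $\pi^D\le\pi^\emptyset$, \eqref{eq:pair} bounds these remainders by $O(\delta^{1/4})$ as well.
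\end{proof}

\begin{cor}\label{cor:conv}
For every $a\ge0$, $\chi(\lambda_N-a/k)/k$ converges. If $k(\lambda-\lambda_N)\to\theta$, then for every integrable density $\mu$, $Q_N(\mu)$ converges to a limit $Q^\theta(\mu)$.
\end{cor}

\begin{proof}
Take any two sequences. Thin them so that $N\le N'$ and Proposition~\ref{prop:agree} applies. If $\lambda\le\lambda_N$, the tree-graph inequality shows that the cluster of the arrows of intensity $\eps k\mu$ has mean size $\eps k\chi(\lambda)\int\mu-O(\eps^2k^2)$ and second moment $O(\eps k^4)$. So for $f\equiv\eps$,
\[
 1-Q^\delta_N(\eps\mu)=\eps^2\frac{\chi(\lambda)}k\int\mu+O(\eps^3),
\]
and the left side does not depend on $\delta$. By Proposition~\ref{prop:lind}, whenever $\theta\le\min(0,-\zeta)$, the first limit of $\chi/k$ at $\theta$ equals the second limit at $\theta+\zeta$. For $\theta=\min(0,-\zeta)$, one of these is $\delta_0$ and the other is at most $(1/\delta_0+|\zeta|/2)^{-1}$. Hence $\zeta=0$, and any two subsequential limits of $\chi/k$ agree. By Proposition~\ref{prop:lind} and \eqref{eq:QQ}, so do any two subsequential limits of $Q_N(\mu)$. The Lipschitz property extends this to all integrable $\mu$.
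\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
Put $r=\chi(\lambda)$ and $z=1-1/r$. Then $dz=(1-\epsilon)d\lambda$, so $\lambda-z=\int_0^z\epsilon/(1-\epsilon)\,dz$. Take $\lambda=\lambda_N-a/k_*$, so that $r/k_*$ has a positive limit by Corollary~\ref{cor:conv}. For $d\le3$, Lemma~\ref{lem:two} gives $k_*(\lambda_N-1)=a-k_*/r+O(a^{-1/2})$. As $a$ is arbitrary, (i) follows.

Since $\partial_zG_r^{*2}=2P*G_r^{*3}$, Lemma~\ref{lem:three}(c) gives
\[
 N(\lambda-1+1/r)=\tfrac12\big(G_r^{*2}(0)-1\big)+O\Big(N\int_1^rg(u)^{8/7}u^{-2}du\Big).
\]
For $d=5$ the error is $O(N^{-1/7})$, which proves (iii). For $d=4$ it is $O(a^{-1/7})$. In that case $P^{*n}(0)=(2\pi\sigma^2n)^{-2}+O(n^{-3})$ \citep[Theorem 2.3.5]{LL}, so $G_r^{*2}(0)-\frac{81}{16\pi^2}\log r$ converges as $r\to\infty$. This proves (ii).
\end{proof}

\subsection{Initial configurations}
Let $H_k^{(\rho)}$ be the restriction of $H_k$ to $|x|\le\rho\sqrt k$. Under the hypotheses of Theorem~\ref{thm:main},
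\begin{equation}\label{eq:kato}
 N^{-1}\|\mu^N*H_k*H_k\|_\infty\ls1,\qquad\lim_{\rho\to0}\limsup_{N\to\infty}N^{-1}\|\mu^N*H_k*H_k^{(\rho)}\|_\infty=0 .
\end{equation}
For $d\le3$ this follows from the Cauchy--Schwarz inequality, since $\beta<d/2$. For $d=4,5$, use $H_k*H_k\ls e_k$ and \eqref{eq:H} for the infectives within distance $\rho'\sqrt k$. The others contribute $O(1)$ to the first quantity and, if $\rho\le\rho'/2$, $O(\rho^2\rho'^{-\beta})$ to the second. We also note that, for fixed $\rho$,
\begin{equation}\label{eq:small}
 H_r\ls H^{(\rho)}_k+o(1)H_k\qquad\text{as }r/k\to0 .
\end{equation}

\begin{lemma}\label{lem:initial}
In case (ii) of Theorem~\ref{thm:main}, $Q_N\to\lim_{\eps\to0}Q^\theta(\mu*\phi_\eps)$, where $\phi_\eps$ is a smooth mollifier supported in the ball of radius $\eps$.
\end{lemma}

\begin{proof}
In $Q_N^\delta$, replace the initial infectives $v$, one at a time, by arrows with density $\phi_\eps(\cdot-\bar v/\sqrt k)$. Let $I$ denote the other sources, and explore the cluster $\cC$ of the current source $v$ first. Write $\chi=\chi(\lambda^\delta)$ and $S=S_{\lambda^\delta}$. Let $\Delta_yu=O(1/k)$ be the effect on $u(I,\emptyset)$ of an arrow of level one at $y$. We claim that the effect of $v$ is
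\begin{equation}\label{eq:linear}
 s\sum_yS(y-\bar v)\Delta_yu+k^{-1}O\Big(\delta^{1/4}+N^{-1}\sum_{w\in I}(H_k*H_\chi)(\bar w-\bar v)\Big).
\end{equation}

There are three errors. First, $\cC$ contains a hit with probability $\ls\delta/k$. Second, removing $\cC$ matters only if some $z\in\cC$ is on a witness. By BK, witnesses from $I$ give the last term in \eqref{eq:linear}. Witnesses from arrows emitted by $\cC$ give, by the tree-graph inequality and \eqref{eq:psi},
\[
 \ls sk^{-3}\,\E\sum_{b,z\in\cC}\psi(b-z)^2\ls sk^{-3}\chi^3\delta^{-3/2}\ls\delta^{1/2}/k,
\]
where $\psi$ is taken at scale $k$ and averaged over the cubes of the two sites. Third, two arrows at $b,b'$ both start witnesses with probability $\ls k^{-2}\psi(b-b')$. So linearizing in the emitted arrows costs $\ls s^2k^{-2}\chi^3\delta^{-3/4}\ls\delta^{1/4}/k$. This proves \eqref{eq:linear}.

By Lemma~\ref{lem:two}, moving $v$ by $O(\eps\sqrt k)$ changes the first term of \eqref{eq:linear} by $\ls(\delta^{1/2}+\eps/\sqrt\delta)/k$. The mean of $I$ is at most $\mu^N$ plus an average of its translates. So the expected last term is $k^{-1}o_\delta(1)$, uniformly in $\eps$, by \eqref{eq:kato} and \eqref{eq:small}. With \eqref{eq:QQ}, the $O(k)$ replacements change $Q_N$ by at most $o_\delta(1)+C\eps/\sqrt\delta$ in the limit.

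Finally, group the infectives by small cubes. By the law of large numbers, the new arrows can be coupled to a Poisson process of intensity $k\mu*\phi_\eps$ with $o(k)$ discrepancies in mean. Apply Corollary~\ref{cor:conv}, and let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Tightness}
This subsection covers both cases of Theorem~\ref{thm:main}. Let $\Omega$ be the set infected by time $Tk$, so that $\E|\Omega|\ls k^2$. No pair of individuals is examined twice in the epidemic. We may therefore let the descendants of different initial infectives use independent copies of the graph. This shows that $\Omega$ is dominated by a sum of independent balls. The same holds after any stopping time.

\begin{lemma}\label{lem:potential}
If $m\le Tk$ and $m/k_*\to0$, then $V_m:=\max_xN^{-1}\sum_{z\in\Omega}H_m(x-\bar z)\to0$ in probability.
\end{lemma}

\begin{proof}
The terms with $|x-\bar z|>\rho\sqrt k$ contribute $o(1)|\Omega|/k^2$, because either $m/k\to0$ or $g(k)\to0$. So it suffices to treat $H_k^{(\rho)}$ in place of $H_m$, and to let $\rho\to0$.

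For a dyadic lattice cube $Q$ of side at most $\sqrt k$, let $|Q|$ be its volume at scale $k$. Let $Y_v(Q)$ be $g(k)/k^2$ times the number of vertices over $Q$ in the independent ball around $v\in I_0$. Put $Y=\sum_vY_v$ and $y=\E Y$. By \eqref{eq:kato}, $y(Q)\ls|Q|^{\beta/d}$. The sum of $y(Q)$ over cubes of one size is $O(1)$.

In the tree-graph inequality, \eqref{eq:3G} shows that each further leaf in $Q$ costs $\ls\|H_k^0*H_k*1_Q\|_\infty\ls k^2|Q|^{4/5}$. Therefore
\[
 \sum_v\E Y_v(Q)^p\ls y(Q)|Q|^{4(p-1)/5}.
\]
As $\beta/d\le3/5$, the variance of $Y(Q)$ is $\ls|Q|^{2(\beta/d+1/10)}$. Rosenthal's inequality now gives, for cubes of one size,
\[
 \sum_Q\E|Y(Q)-y(Q)|^{30}\ls|Q|^{28(\beta/d+1/10)}\le|Q|^{30(\beta/d+1/20)+1/10}.
\]
Hence $\xi=\sup_Q|Y(Q)-y(Q)|/|Q|^{\beta/d+1/20}$ is tight. Decompose $H_k^{(\rho)}(x-\cdot)$ into dyadic shells, each covered by $O(1)$ cubes. The quantity to be estimated is then $\ls N^{-1}\|\mu^N*H_k*H_k^{(C\rho)}\|_\infty+\xi\rho^{d/20}$, and \eqref{eq:kato} applies.
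\end{proof}

Write $X_n(\varphi)=\ip{\cF_kX_n^N,\varphi}$.

\begin{lemma}\label{lem:average}
Let $m=[\eps k]$. As $N\to\infty$ and then $\eps\to0$,
\[
 \frac1{1+X_\nu(1)}\Big(\frac1m\sum_{n=0}^mX_{\nu+n}(\varphi)-X_\nu(\varphi)\Big)\longrightarrow0\quad\text{in probability,}
\]
uniformly over stopping times $\nu\le(T-1)k$ and $1$-Lipschitz $\varphi:\R^d\to[0,1]$.
\end{lemma}

\begin{proof}
List $I_\nu$ as $v_1,v_2,\dots$, and let $\xi_i$ be the $\varphi$-masses of independent balls of radius $m$ around them. By Lemma~\ref{lem:marks} and \eqref{eq:thin}, $\E\xi_i=m(\varphi(\bar v_i/\sqrt k)+o(1))$. Also $\E\xi_i^2\ls m^3$. So, given the past, $\sum\xi_i/(km)$ has mean $X_\nu(\varphi)+o(1)X_\nu(1)$ and variance $\ls\eps X_\nu(1)$. By domination, this proves the upper bound.

For the lower bound, let $\Omega_0$ be the set infected by time $\nu$. Obtain $\Omega_i$ by adding to $\Omega_{i-1}$ the ball of radius $m$ around $v_i$ in the graph with $\Omega_{i-1}\setminus\{v_i\}$ deleted. These balls are disjoint, are infected during $[\nu,\nu+m]$, and use only unexamined pairs. Complete them to independent full balls. A vertex of the $i$th full ball is lost only if its geodesic passes through $\Omega_{i-1}\setminus\{v_i\}$. By BK, the conditional mean loss is
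\[
 \ls mN^{-1}\sum_{z\in\Omega_{i-1}}H_m(\bar v_i-\bar z)\le mV_m .
\]
Stop when the first of these bounds exceeds $\eta m$, and use Markov's inequality. By Lemma~\ref{lem:potential}, the total loss is $o(m|I_\nu|)$ in probability.
\end{proof}

\begin{prop}\label{prop:tight}
The processes $\cF_kX^N_{[kt]}$ are tight, and all their limits are continuous.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:average} at the first time that $X_n(1)$ exceeds a large constant. Since $\E|\Omega|\ls k^2$, the supremum of the total mass over a bounded time interval is tight. The same argument, with $\varphi$ vanishing on a large ball and equal to one outside a larger ball, gives compact containment.

If $\nu\le\nu'\le\nu+o(k)$ are stopping times, their averages in Lemma~\ref{lem:average} differ by two blocks of $o(k)$ generations. Each block begins at a stopping time, so it is negligible by domination. Hence $X_{\nu'}(\varphi)-X_\nu(\varphi)\to0$ in probability. This is the criterion of \citet{Al} for tightness of $X(\varphi)$. Together with compact containment it gives tightness of the measure-valued process \citep{Ja}.

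Given the past, $X^N_{n+1}(x)$ is binomial with parameters $N-\sum_{i\le n}X^N_i(x)$ and $1-\exp\{-\lambda(P*X^N_n)(x)/N\}$, independently over $x$. By Lemma~\ref{lem:potential}, $\max_x\sum_{i\le Tk}X_i^N(x)/N\to0$ in probability. So the conditional mean of $X_{n+1}(\varphi)$ is $X_n(\varphi)+o(1)$, uniformly in $n$. While the total mass is bounded, deviations of fixed size have probability $O(e^{-ck})$. Thus the largest jump tends to zero.
\end{proof}

\subsection{Identification of the limits}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Proposition~\ref{prop:tight}, it suffices to show that $Q_N\to e^{-\ip{\mu,v_0}}$, with $v$ as in \eqref{eq:sbm}. Here $s=1/(\delta k)$, $\chi=\chi(\lambda-s)\sim\delta k$, and $g(\chi)\to0$.

The modified epidemic is dominated, level by level, by the branching process in which every source receives an independent cluster of the undeleted graph. The mean size of this process up to level $t/\delta$ is $(\ip{\mu,1}t+O(\delta)+o(1))k^2$. On the other hand, since $k\ll k_*$, the lower bound in the proof of Lemma~\ref{lem:average} applies with $\nu=0$ and $m=[tk]$. As $\sum\xi_i/k^2$ is bounded in $L^2$, the epidemic has mean size at least $(\ip{\mu,1}t-o(1))k^2$ by time $tk$. In view of Lemma~\ref{lem:marks}, we may replace the epidemic by the branching process, at a cost $o_\delta(1)$.

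Let $1-w_\ell(x)/k$ be the Laplace functional of the family of one vertex at $x$ with level $\ell$. With $\cC$ the cluster of that vertex,
\[
 w_\ell(x)=k\,\E\Big[1-\exp\Big\{-k^{-2}\sum_{b\in\cC}\big(f_{\delta\ell}(b)+\delta^{-1}(P*w_{\ell+1})(b)\big)\Big\}\Big].
\]
This recursion has Lipschitz constant $s\chi=1+o(1)$ in the supremum norm. Substitute $v=v_{\delta(\ell+1)}$ for $w_{\ell+1}$, expand the exponential, and let $N\to\infty$. By Lemma~\ref{lem:two} the linear term becomes
\[
 \Gamma_\delta*(f+v/\delta)=v+\delta(f+\sigma^2\Delta v/2)+o(\delta).
\]
By Lemma~\ref{lem:three}(a) and the tree-graph inequality, the quadratic term is $-\delta v^2/2+o(\delta)$. Since $\E|\cC|^3\ls\chi^5$, the remainder is $O(\delta^2)$. The sum is $v_{\delta\ell}+o(\delta)$, uniformly. After $T/\delta$ steps we have $\|w_0-v_0\|_\infty=o_\delta(1)$ in the limit. Taking the product over $I_0$ completes the proof.
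\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Proposition~\ref{prop:tight} and Lemma~\ref{lem:initial} give convergence to a law that depends only on $d,\theta,\mu$.

Let $\mu$ and $\nu$ be continuous, compactly supported densities. By Remark~\ref{rem:H}, $\PP^\theta_\mu$ is defined, and by Lemma~\ref{lem:initial} its Laplace functional is $Q^\theta(\mu)$. Take independent Poisson processes of arrows with intensities $k\mu$ and $k\nu$. Consider the probability that their sets of endpoints are more than $kt$ apart in $\cG_\lambda$. Condition on the first process and the graph, and approximate the function $1_{[0,t]}\otimes\nu$ by test functions $f$. The probability then converges to $\E^\theta_\mu e^{-\ip{L_t,\nu}}$. It is symmetric in $\mu$ and $\nu$, which proves \eqref{eq:dual}.

Suppose that the branching property held. Then by \eqref{eq:dual},
\[
 \E^\theta_\mu e^{-2\ip{L_t,\nu}}=\E^\theta_{2\nu}e^{-\ip{L_t,\mu}}=\big(\E^\theta_\nu e^{-\ip{L_t,\mu}}\big)^2=\big(\E^\theta_\mu e^{-\ip{L_t,\nu}}\big)^2 .
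\]
So $X$ would be deterministic for every such $\mu$. Fix $\mu\neq0$, and for $k=\eps k_*$ choose evenly spread configurations with $\cF_k\mu^N\Rightarrow\mu$. For each fixed $\eps$ the process at scale $k$ would be asymptotically deterministic. This would remain true if $\eps\to0$ slowly enough with $N$, contradicting (i).
\end{proof}

\section{Appendix: Proofs of Lemmas \ref{lem:two} and \ref{lem:three}}

\subsection{Proof of Lemma \ref{lem:two}}
The proof is a bootstrap in $\lambda$. Arguments of this kind are standard in high dimensions; see \citet{HaS}, and \citet{DP} and \citet{DMPS} for versions without the lace expansion.

\step{A. Random walk estimates.}
Let $\phi_n(x)=n^{-d/2}e^{-c|x|^2/n}$. By Lemmas 2 and 3 of \citet{LZ},
\[
 P^{*n}\ls\phi_n,\qquad|P^{*n}(x)-P^{*n}(y)|\ls\big(1\wedge|x-y|/\sqrt n\big)\big(\phi_n(x)+\phi_n(y)\big).
\]
Splitting $P^{*n}$ into two halves bounds its second differences in the same way, with the square of the prefactor. Sum over $n$, and take $c_0$ small. This gives $G_R\ls H_R$ and
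\begin{equation}\label{eq:second}
 |G_R^{*2}(x+y)+G_R^{*2}(x-y)-2G_R^{*2}(x)|\ls(|y|^2\wedge R)\sum_{e\in\{0,\pm y\}}H_R(x+e).
\end{equation}

Next, for $r\le R$ and $p\in\{0,1\}$,
\begin{equation}\label{eq:conv}
 \sum_y(|y|^2\wedge R)^pH_r(y)H_R(x-y)\ls r^{1+p}H_R(x).
\end{equation}
By the triangle inequality it suffices to check this for $H^0$. Where $|x-y|\ge|x|/2$, use $H^0_R(x-y)\ls H^0_R(x)$ and $\sum|y|^{2p}H^0_r(y)\ls r^{1+p}$. Elsewhere $|y|$ is comparable to $|x|$. That part of the sum is $\ls(1+|x|)^{d+2p}H^0_r(x)H^0_R(x)$ if $|x|\le\sqrt R$, and $\ls R^{1+p}H^0_r(x)$ otherwise. Both are $\ls r^{1+p}H_R^0(x)$.

\step{B. The triangle.}
Suppose that $S=S_\lambda\ls H_r$, where $r=\chi(\lambda)$. By Russo's formula, $\partial_\lambda\tau=\tau J\tau-\mathcal E$. The error $\mathcal E(v,b)\ge0$ comes from connections, from the far end of the new edge to $b$, that must pass through $\cC(v)$. By BK and the tree-graph inequality,
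\begin{equation}\label{eq:err}
 \mathcal E(v,b)\le\sum_{w,x,y,z}\tau(v,w)\tau(w,x)\tau(w,z)J(x,y)\tau(y,z)\tau(z,b).
\end{equation}
Sum over the label of $b$, keeping the notation $\mathcal E$. As $J$ does not depend on labels, the right side becomes $1/N$ times the same sum over sites, with $S$ and $P$ in place of $\tau$ and $J$. Apply \eqref{eq:3G} at $w$ and at $z$. Young's inequality gives $\|(H^0_r)^{*3}\|_\infty\le\|H_r^0\|_{3/2}^3\ls r^{3-d/2}$. With \eqref{eq:conv}, we obtain
\[
 \mathcal E\ls g(r)\,rH_r,\qquad0\le\epsilon=r^{-2}\sum_x\mathcal E(x)\ls g(r).
\]

\step{C. The bootstrap.}
Let $D=S-G_r$. Suppose that $|D|\le g(r)^{1/2}H_r$ on $[0,\lambda]$, and let $R=\chi(\lambda)\le\delta_0k_*$. Then Step B applies on this interval, and $\epsilon\le1/2$ if $\delta_0$ is small. Since $\partial_\lambda G_r=(1-\epsilon)G_r*P*G_r$,
\[
 \partial_\lambda D=2(1-\epsilon)G_r*P*D+h,\qquad h=(1-\epsilon)D*P*D+\epsilon S*P*S-\mathcal E .
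\]
The source $h$ is even and sums to zero, and $|h|\ls g(r)\,rH_r$. As $D=0$ at intensity $0$, Duhamel's formula reads
\[
 D_\lambda=\int_0^\lambda\big(\mathrm{Id}+(1/r-1/R)P*G_R\big)^{*2}*h\,d\lambda_1,\qquad r=\chi(\lambda_1).
\]
By \eqref{eq:conv}, $|G_R*h|\ls g(r)r^2H_R$. By the symmetry and zero sum of $h$, together with \eqref{eq:second} and \eqref{eq:conv}, $|G_R^{*2}*h|\ls g(r)r^3H_R$. So the integrand is $\ls g(r)rH_R$. Since $d\lambda_1\le2\,dr/r^2$, we get $|D_\lambda|\le Cg(R)H_R$. This is at most $\frac12g(R)^{1/2}H_R$ if $\delta_0$ is small.

The bootstrap hypothesis is a closed condition on $\lambda$. Iterating \eqref{eq:SL} and using \eqref{eq:conv} gives $0\le S_{\lambda+\eta}-S_\lambda\ls\eta RH_R$ for small $\eta$, and the same holds for $G$. So the improved bound implies the hypothesis on a longer interval. Hence it holds as long as $\chi\le\delta_0k_*$. \qed

\subsection{Proof of Lemma \ref{lem:three}}
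(a) Let $M=\E|\cC|^2$, where $\cC=\cC(v)$. The tree-graph inequality gives $M\le r^3$. By Russo's formula,
\[
 M'=\sum_{x,y}J(x,y)\,\E\big[1\{x\in\cC\}\big(2|\cC||\cC_1|+|\cC_1|^2\big)\big],
\]
where $\cC_1$ is the cluster of $y$ in an independent graph with $\cC$ deleted. Replacing $\cC_1$ by the undeleted cluster $\cC_0$ gives $3rM$, and raises the integrand by at most $2(|\cC|+|\cC_0|)(|\cC_0|-|\cC_1|)$.

Without the factor $|\cC|+|\cC_0|$, this error is bounded by the diagram \eqref{eq:err}, whose sum is $\ls gr^2$. The factor attaches one more leaf to a line of that diagram. This replaces $S$ on that line by $rS*S\ls r^2H_r$. Hence $M'\ge3rM-Cgr^4$, and so $(M/r^3)'\ge-Cgr$. Integrate from $\lambda=0$, where $M=r=1$.

(b) The upper bound $r^2$ follows from BK. The number of vertices common to all paths from $v$ to $b$ exceeds the number of pivotal edges. So the sum is at least $\lambda\chi'+\chi$. As $1/\chi\ge1-\lambda$, this is at least $(1-Cg)r^2$.

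(c) We have $\epsilon r^2=\sum_{x,b}\E[1\{x\in\cC\}(\pi^\emptyset-\pi^{\cC})(\bar x;b)]$, with $\pi$ taken at intensity $\lambda$. Apply \eqref{eq:newton} with $n=2$. By Lemma~\ref{lem:diagram} and the integration in Lemma~\ref{lem:norm}(a), the remainder is $\ls\kappa^4(\kappa r)^2(r/\kappa)^4=g^2r^2$.

The first-order term is $N^{-1}\sum_{y\in\Z^d}a_1(y)a_2(y)$. Here $a_1(y)$ is the mean number of pairs $x,z\in\cC$ with $\bar z-\bar x=y$, and $a_2(y)=\sum_{\bar z=y}\sum_b|\Delta_z\pi^\emptyset(0;b)|$. These satisfy
\[
 a_1\le rS*S,\qquad a_2\le rP*S .
\]
By (a) and (b), each inequality loses a fraction $O(g)$ of the total mass.

Replace $a_1,a_2$ by their upper bounds. The region $1+|y|\le\eta\sqrt r$ changes $\epsilon$ by $\ls g\int_{|x|\ls\eta}\psi^3\ls g\eta^{d/10}$. Outside this region each upper bound is $\ls r^{-d/2}\eta^{-3d/5}$ times its total mass, so the change is $\ls g^2\eta^{-3d/5}$. Taking $\eta^{7d/10}=g$ gives $\epsilon=N^{-1}(P*S^{*3})(0)+O(g^{8/7})$. By Lemma~\ref{lem:two}, replacing $S$ by $G_r$ costs $O(g^2)$. \qed

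\begin{thebibliography}{99}

\bibitem[Aizenman and Newman(1984)]{AN}
Aizenman, M. and Newman, C.~M. (1984), ``Tree graph inequalities and critical behavior in percolation models,'' \textit{J. Statist. Phys.}, 36, 107--143.

\bibitem[Aldous(1978)]{Al}
Aldous, D. (1978), ``Stopping times and tightness,'' \textit{Ann. Probab.}, 6, 335--340.

\bibitem[Bhamidi et~al.(2014)]{BBSW}
Bhamidi, S., Broutin, N., Sen, S. and Wang, X. (2014), ``Scaling limits of random graph models at criticality: universality and the basin of attraction of the Erd\H{o}s--R\'enyi random graph,'' arXiv:1411.3417.

\bibitem[Blanc-Renaudie and Hutchcroft(2026)]{BH}
Blanc-Renaudie, A. and Hutchcroft, T. (2026), ``Super-Brownian limits and the $k$-point function for high-dimensional percolation,'' arXiv:2607.22387.

\bibitem[Borgs et~al.(2005)]{BCHSS}
Borgs, C., Chayes, J.~T., van der Hofstad, R., Slade, G. and Spencer, J. (2005), ``Random subgraphs of finite graphs: I. The scaling window under the triangle condition,'' \textit{Random Structures Algorithms}, 27, 137--184.

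\bibitem[Duminil-Copin et~al.(2026)]{DMPS}
Duminil-Copin, H., Markar, A., Panis, R. and Slade, G. (2026), ``A random walk approach to high-dimensional critical phenomena,'' arXiv:2605.21438.

\bibitem[Duminil-Copin and Panis(2024)]{DP}
Duminil-Copin, H. and Panis, R. (2024), ``An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$,'' arXiv:2410.03647.

\bibitem[Grimmett(1999)]{Gr}
Grimmett, G. (1999), \textit{Percolation}, Berlin: Springer, 2nd ed.

\bibitem[Hara and Slade(1990)]{HaS}
Hara, T. and Slade, G. (1990), ``Mean-field critical behaviour for percolation in high dimensions,'' \textit{Comm. Math. Phys.}, 128, 333--391.

\bibitem[van der Hofstad and Sakai(2005)]{HS}
van der Hofstad, R. and Sakai, A. (2005), ``Critical points for spread-out self-avoiding walk, percolation and the contact process above the upper critical dimensions,'' \textit{Probab. Theory Related Fields}, 132, 438--470.

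\bibitem[Hong(2023a)]{H23a}
Hong, J. (2023a), ``Rescaled SIR epidemic processes converge to super-Brownian motion in four or more dimensions,'' arXiv:2309.08926.

\bibitem[Hong(2023b)]{H23b}
Hong, J. (2023b), ``A lower bound for $p_c$ in range-$R$ bond percolation in four, five and six dimensions,'' arXiv:2307.01466.

\bibitem[Hutchcroft(2025)]{Hu}
Hutchcroft, T. (2025), ``Critical long-range percolation I: High effective dimension,'' arXiv:2508.18807.

\bibitem[Jakubowski(1986)]{Ja}
Jakubowski, A. (1986), ``On the Skorokhod topology,'' \textit{Ann. Inst. H. Poincar\'e Probab. Statist.}, 22, 263--285.

\bibitem[Lalley(2009)]{L09}
Lalley, S.~P. (2009), ``Spatial epidemics: critical behavior in one dimension,'' \textit{Probab. Theory Related Fields}, 144, 429--469.

\bibitem[Lalley et~al.(2014)]{LPZ}
Lalley, S.~P., Perkins, E.~A. and Zheng, X. (2014), ``A phase transition for measure-valued SIR epidemic processes,'' \textit{Ann. Probab.}, 42, 237--310.

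\bibitem[Lalley and Zheng(2010)]{LZ}
Lalley, S.~P. and Zheng, X. (2010), ``Spatial epidemics and local times for critical branching random walks in dimensions 2 and 3,'' \textit{Probab. Theory Related Fields}, 148, 527--566; arXiv:0901.0246.

\bibitem[Lawler and Limic(2010)]{LL}
Lawler, G.~F. and Limic, V. (2010), \textit{Random Walk: A Modern Introduction}, Cambridge University Press.

\bibitem[Polchinski(1984)]{Po}
Polchinski, J. (1984), ``Renormalization and effective Lagrangians,'' \textit{Nuclear Phys. B}, 231, 269--295.

\end{thebibliography}
\end{document}
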